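\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\Prob{\mathbb P}
\def\F{\mathcal F}
\def\Lip{\mathcal L}
\def\Per{\mathcal P}
\def\U{\mathsf U}
\def\d{\mathrm d}
\def\e{\mathrm e}
\def\eps{\varepsilon}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Spectral properties of horocycle flows: variable curvature and the critical
H\"older exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study flows which parametrise the unstable manifolds of a codimension one Anosov
flow. We show that the hypothesis under which B. Marcus proved that such a minimal flow
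is mixing already implies countable Lebesgue spectrum. This applies to the unit speed
horocycle flow of a compact surface of variable negative curvature, and to its $C^1$
time changes. For compact surfaces of constant negative curvature, we determine the
exact range of H\"older exponents: every time change of class $C^\beta$ has countable
Lebesgue spectrum if $\beta>1/2$, while some time change of class $C^{1/2}$ has a
non-constant eigenfunction.
\end{abstract}

\section{Introduction}

The ergodicity of a horocycle flow does not depend on the speed at which its orbits are
travelled, but its spectrum does. It is therefore natural to ask which parametrisations
have \emph{countable Lebesgue spectrum}, meaning that the generator, restricted to the
orthocomplement of the constants, is unitarily equivalent to multiplication by the
variable in $\mathrm L^2(\R;\ell^2)$.

In constant curvature, O. S. Parasyuk \cite{Par53} proved this property for the
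classical parametrisation in 1953. A. G. Kushnirenko \cite{Kus74} obtained mixing for
small time changes in 1974. In 1977, B. Marcus \cite{Mar77} obtained mixing for all
minimal $W^{\rm u}$ flows satisfying a first order regularity condition, including
horocycle flows in variable curvature. A. Katok and J.-P. Thouvenot \cite{KT06}
conjectured that sufficiently smooth time changes of the classical flow have countable
Lebesgue spectrum. Absolute continuity was proved by G. Forni and C. Ulcigrai
\cite{FU12}, who also identified the maximal spectral type, and by R. Tiedra de Aldecoa
\cite{Tie12,Tie15}. The conjecture was then settled by B. Fayad, G. Forni and A.
Kanigowski \cite{FFK21}. L. Simonelli \cite{Sim18} treated smooth time changes of
unipotent flows, with a smallness condition in the non-compact case, and D. Ravotti
\cite{Rav25} recently obtained locally bounded spectral densities for time changes of
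Sobolev order $6$. The lowest regularity for which we know absolute continuity to have
been proved is that of Tiedra de Aldecoa \cite[Thm.~3.8]{Tie17}, slightly below $C^2$.
That theorem is stated for $W^{\rm u}$ flows, but it requires the uniformly expanding
parametrisation to be $C^1$, and variable curvature is left open there
\cite[Rem.~3.9(b)]{Tie17}. At the other extreme, continuous time changes can have
eigenvalues, by results of M. Ratner \cite{Rat78} and of D. Ornstein and M. Smorodinsky
\cite{OS78}.

We prove two results. First, \emph{Marcus's condition alone implies countable Lebesgue
spectrum}. This removes two of the three assumptions of \cite[Thm.~3.8]{Tie17},
strengthens its conclusion, and covers variable curvature. Second, on a compact
hyperbolic surface, \emph{all time changes of class $C^\beta$ have countable Lebesgue
spectrum if and only if $\beta>1/2$}. The mechanism behind the positive results is the
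shearing of geodesic arcs, as in \cite{Mar77,FU12}, with an averaging along the flow as
in \cite{Tie17}. However, we do not use Mourre theory, which needs the errors at dyadic
scales to be summable in operator norm \cite{ABG96}. We use instead an entropy estimate,
which only needs them to be square summable in $\mathrm L^2$. It is in the spirit of the
square conditions of S. Kakutani \cite{Kak48} and L. Carleson \cite{Car67}.

The paper is organised as follows. Section \ref{Sec_criterion} contains the criterion
for countable Lebesgue spectrum (Propositions \ref{Prop_ac} and \ref{Prop_Lebesgue}). In
Section \ref{Sec_Wu}, we apply it to $W^{\rm u}$ flows (Theorem \ref{Thm_Wu}). In
Section \ref{Sec_constant}, we apply it to time changes above the exponent $1/2$, on
surfaces of finite area (Theorem \ref{Thm_above}), and we construct the $C^{1/2}$
counterexample (Theorem \ref{Thm_half}). We write $\eps_k:=2^{-k}$,
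$\langle x\rangle:=(1+x^2)^{1/2}$, and $a\lesssim b$ for $a\le Cb$ with $C$ independent of
the scales involved.

\section{A criterion for countable Lebesgue spectrum}\label{Sec_criterion}

In this section, we show that a unitary group which is approximately self-similar, with
square summable errors, has absolutely continuous spectrum. We then determine the
multiplicity for the flows under study.

\subsection{Absolutely continuous spectrum}

Let $K$ be the density of the sum of five independent uniform variables on $[0,1]$, and
let $K_k:=\eps_k^{-1}K(\cdot/\eps_k)$.

\begin{Lemma}\label{Lemma_entropy}
Let $\sigma$ be a finite positive measure on $\R$ with compact support. Set
$g_k:=(\sigma*K_k)^{1/2}$ and
$\delta_k:=\sup_{|r|\le\eps_k}\|g_k(\cdot-r)-g_k\|_2$. If $\sum_k\delta_k^2<\infty$, then
$\sigma$ has a density $g^2$, with $\|g-g_k\|_2^2\lesssim\sum_{j\ge k}\delta_j^2$.
\end{Lemma}

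\begin{proof}
Set $F_k:=g_k^2$ and $S(F):=\int F\log F$. One obtains $F_k$ from $F_{k+1}$ by applying
five times the operator $F\mapsto\frac12\big(F+F(\cdot-\eps_{k+1})\big)$. Since
$(\sqrt a-\sqrt b)^2$ is jointly convex, this operator does not increase
$\|\sqrt F(\cdot-\eps_{k+1})-\sqrt F\|_2$. So, the inequality
$$
\tfrac12(a\log a+b\log b)-\tfrac{a+b}2\log\tfrac{a+b}2\lesssim(\sqrt a-\sqrt b)^2
$$
gives $S(F_{k+1})-S(F_k)\lesssim\delta_{k+1}^2$. For $n>k$, we have $F_k=F_n*p$ with $p$ a
probability measure on $[0,5\eps_k]$. Using $(\sqrt a-\sqrt b)^2\le a\log(a/b)-a+b$, we
get
$$
\int p(\d r)\,\|g_n(\cdot-r)-g_k\|_2^2\le S(F_n)-S(F_k)\lesssim\sum_{j>k}\delta_j^2.
$$
As $\|g_k(\cdot+r)-g_k\|_2\le5\delta_k$ on the support of $p$, it follows that
$\|g_n-g_k\|_2^2\lesssim\sum_{j\ge k}\delta_j^2$. Thus $g_n$ converges in $\mathrm L^2$,
and the square of its limit is the density of $\sigma$.
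\end{proof}

Let $\U_s=\e^{-isH}$ be a strongly continuous unitary group, and let $\sigma_\varphi$ be
the spectral measure of a vector $\varphi$. We set
$$
d_k(\varphi)^2:=\int_0^{\eps_k}\d t\,\inf_W\int_\R\d s\,
\frac{\|W\U_s\varphi-\U_{\e^ts}\varphi\|^2}{(1+\eps_k|s|)^6},
$$
where $W$ runs over the isometries of the Hilbert space.

\begin{Proposition}[Absolute continuity]\label{Prop_ac}
Suppose that $\sum_kd_k(\varphi)^2<\infty$, and let
$0\le\chi\in C^\infty_{\rm c}(\R\setminus\{0\})$. Then, $\chi^2\sigma_\varphi$ has a
density $F$, and for $k\ge k_0(\chi)$
$$
\|F-F*K_k\|_1^2\le C_\chi\|\varphi\|^2
\sum_{j\ge k}\big(d_j(\varphi)^2+\eps_j^2\|\varphi\|^2\big).
$$
\end{Proposition}

\begin{proof}
Write $\eps:=\eps_k$ and $e_k:=d_k(\varphi)+\eps\|\varphi\|$. The function $q:=\sqrt K$
has compact support, is piecewise smooth, and is $C^1$, because $K(x)=K(5-x)=x^4/24$ on
$[0,1]$. So, $q(E)=\int\d s\,\kappa(s)\e^{iEs}$ with
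$|\kappa(s)|\lesssim(1+|s|)^{-3}$. Set $q_\eps:=\eps^{-1/2}q(\cdot/\eps)$ and
$$
v_t(E):=\big\|q_\eps(E-\e^tH)\varphi\big\|
=\Big\|\eps^{1/2}\int\d s\,\kappa(\eps s)\e^{iEs}\U_{\e^ts}\varphi\Big\|.
$$
Applying $W$ inside the norm does not change $v_0$. Hence Plancherel's theorem gives
$\eps^{-1}\int_0^\eps\d t\,\|v_t-v_0\|_2^2\lesssim d_k(\varphi)^2$.

Let $(D_tv)(E):=\e^{t/2}v(\e^tE)$ be the unitary group of dilations. We have
$D_tv_t(E)=\|(D_tq_\eps)(E-H)\varphi\|$, and so
$\|D_tv_t-v_0\|_2\le\|D_tq-q\|_2\|\varphi\|\lesssim|t|\|\varphi\|$. Therefore
$\omega(t):=\|D_tv_0-v_0\|_2$ has mean $\lesssim e_k$ on $[0,\eps]$. Since $\omega$ is
even and subadditive, we get $\omega(t)\lesssim e_k$ for $|t|\le A\eps$, for any fixed
$A$.

Now let $g_k:=((\chi^2\sigma_\varphi)*K_k)^{1/2}$, that is,
$g_k(E)=\|q_\eps(E-H)\chi(H)\varphi\|$. As $\chi$ is Lipschitz,
$\|g_k-\chi v_0\|_2\lesssim\eps\|\varphi\|$, and thus
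$\|g_k(\e^t\,\cdot\,)-g_k\|_2\lesssim e_k$ for $|t|\le A\eps$. For large $k$, the support
of $g_k$ lies in a fixed compact subset of $\R\setminus\{0\}$. Subadditivity and the
substitution $E+r=\e^tE$ then give, for some $A=A(\chi)$,
$$
\delta_k^2\lesssim\frac1\eps\int_{|r|\le2\eps}\d r\int\d E\,|g_k(E+r)-g_k(E)|^2
\lesssim\frac1\eps\int_{|t|\le A\eps}\d t\,\|g_k(\e^t\,\cdot\,)-g_k\|_2^2\lesssim e_k^2.
$$
We conclude with Lemma \ref{Lemma_entropy} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Multiplicity}

The settings of Sections \ref{Sec_Wu} and \ref{Sec_constant} share the following
standard features.
\begin{enumerate}
\item[(i)] A manifold $M$ carries an Anosov flow $\{f_t\}$ and a continuous flow
$\{h_s\}$ whose orbits are the unstable manifolds. One has
$f_th_sx=h_{s^*(t,s,x)}f_tx$, with $|\partial_2s^*-1|\lesssim|t|$ for $|t|\le1$.
\item[(ii)] The flow $\{\phi_s\}$ is a time change of $\{h_s\}$ with speed bounded above
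and below. It is ergodic for an invariant probability measure $\mu$ of full support, and
almost no orbit is closed.
\item[(iii)] There are $\delta>0$ and a small disc $\Sigma$ in a stable manifold such
that $\Pi(t,s,y):=h_sf_ty$ maps $(-2\delta,2\delta)^2\times\Sigma$ homeomorphically onto
an open set, and $\{f_t\}$ has no period smaller than $4\delta$.
\end{enumerate}
We take $\U_s\varphi:=\varphi\circ\phi_s$ in $\mathrm L^2(M,\mu)$, and we let $\Lip$ be
the space of Borel functions with finite norm
$$
\|\varphi\|_\Lip:=\sup_x|\varphi(x)|+\sup_{x,\,t\ne0}
\frac{|\varphi(f_tx)-\varphi(x)|+|\varphi(h_tx)-\varphi(x)|}{|t|}.
$$
By (i), $\Lip$ contains $x\mapsto\iint\d t\,\d s\,\eta(t,s)\psi(h_sf_tx)$ for
$\psi\in C_{\rm c}(M)$ and $\eta\in C^\infty_{\rm c}((-1,1)^2)$. So $\Lip$ is dense in
$\mathrm L^2(M,\mu)$. The use of functions supported in a flow box in the next proof
comes from \cite{FU12,FFK21}. Here, Proposition \ref{Prop_ac} replaces the square
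integrability of correlations needed there.

\begin{Proposition}[Countable Lebesgue spectrum]\label{Prop_Lebesgue}
Suppose that there is $(c_k)\in\ell^2$ such that
$d_k(\varphi)\le c_k\|\varphi\|_\Lip$ for all $\varphi\in\Lip$ and all large $k$. Then,
$\{\phi_s\}$ has countable Lebesgue spectrum.
\end{Proposition}

\begin{proof}
By Proposition \ref{Prop_ac} and ergodicity, the spectrum is absolutely continuous in
the orthocomplement of the constants. We fix $N$ and show that the multiplicity is at
least $N$ at Lebesgue almost every point.

Call plaques the sets $\Pi((-2\delta,2\delta)^2\times\{y\})$. If $f_ty$ and $f_{t'}y$
were on the same unstable manifold with $0<t'-t<4\delta$, then $f_{t-t'}$ would preserve
and eventually contract this manifold. It would have a fixed point, contrary to (iii).
So, a non-closed $h$-orbit meets a plaque in at most one arc, of length $4\delta$. By
Poincar\'e recurrence, plaques have measure zero.

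Take a non-zero $0\le\eta\in C^\infty_{\rm c}((-\delta,\delta))$. Set
$\varphi_0(\Pi(t,s,y)):=\eta(t)\eta(s)$, and $\varphi_0:=0$ outside the box. For
$I\subset\Sigma$, let $\varphi_I$ be the restriction of $\varphi_0$ to the plaques with
$y\in I$. Choose finite partitions $\mathcal I_n$ of $\Sigma$ whose mesh tends to $0$ and
with $\max_{I\in\mathcal I_n}\|\varphi_I\|_1\to0$. Define
$$
\varphi^i_n:=\sum_{I\in\mathcal I_n}\zeta^i_I\varphi_I,\quad i=1,\dots,N,
$$
with independent symmetric random signs $\zeta^i_I$. The signs are constant on plaques,
so $\|\varphi^i_n\|_\Lip\lesssim1$ by (i).

Let $c_{II'}(s):=\langle\varphi_I,\U_s\varphi_{I'}\rangle\ge0$. The correlation
$\langle\varphi^i_n,\U_s\varphi^j_n\rangle$ has variance at most
$2\sum_{I,I'}c_{II'}(s)^2\lesssim\max_I\|\varphi_I\|_1$. Its mean
$\delta_{ij}\sum_Ic_{II}(s)$ tends to $\delta_{ij}C_0(s)$, where $C_0(s)$ is the integral
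of $\varphi_0(x)\varphi_0(\phi_sx)$ over the points $x$ lying in the same plaque as
$\phi_sx$. Hence we can fix the signs so that the correlations converge to
$\delta_{ij}C_0$ in $\mathrm L^2(\e^{-|s|}\d s)$, and so pointwise, since they are
uniformly Lipschitz. The function $C_0$ has compact support and $C_0(0)>0$. It is thus
the Fourier transform of a non-zero real-analytic density $F_0$, and $F_0>0$ almost
everywhere.

The spectral measures of $\varphi^i_n+c\varphi^j_n$, $c\in\{0,\pm1,\pm\sqrt{-1}\}$,
converge weakly. As the bound of Proposition \ref{Prop_ac} is uniform in $n$, their
densities converge in $\mathrm L^1_{\rm loc}(\R\setminus\{0\})$. By polarisation, the
matrix of spectral densities of $\varphi^1_n,\dots,\varphi^N_n$ converges to
$F_0\,\mathrm{Id}$ almost everywhere along a subsequence. At almost every point, one of
these Gram matrices therefore has rank $N$.
\end{proof}

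\section{Minimal $W^{\rm u}$ flows}\label{Sec_Wu}

In this section, we work in the setting of \cite{Mar77,Tie17}. Let $\{f_t\}$ be a
$C^{1+\varepsilon}$ Anosov flow on a compact connected manifold $M$, with
one-dimensional orientable unstable foliation, and let $X$ denote differentiation along
$\{f_t\}$. Let $\{\phi_s\}$ be a minimal $W^{\rm u}$ flow, that is, a continuous minimal
flow whose orbits are the unstable manifolds. It has a unique invariant probability
measure $\mu$ \cite{BM77,Mar75}. We take $h=\phi$, so that
$f_t\phi_sx=\phi_{s^*(t,s,x)}f_tx$. Our only assumption is the one of
\cite[Sec.~4]{Mar77}, which is also \cite[Ass.~2.4]{Tie17}.

\begin{Assumption}\label{ass_Marcus}
The derivative $\partial_1\partial_2s^*$ exists and is continuous on
$\R\times\R\times M$.
\end{Assumption}

Set $u:=(\partial_1\partial_2s^*)(0,0,\cdot\,)\in C(M)$. The group laws of the two flows
give
\begin{equation}\label{eq_s_star}
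s^*(t,s,x)=\int_0^s\d r\,J_t(\phi_rx),\qquad J_t(x):=\exp\int_0^t\d a\,u(f_ax).
\end{equation}
The mean $\bar u:=\int\d\mu\,u$ is the topological entropy of $f_1$, and so $\bar u>0$
\cite[Lemma~2.5]{Tie17}. By \eqref{eq_s_star}, the flow $f_{-t}\phi_sf_t$ is a time
change of $\{\phi_s\}$ which preserves $J_t\mu$. Unique ergodicity gives
$(f_t)_*(J_t\mu)=c(t)\mu$, where $c(t)=\int\d\mu\,J_t$ is multiplicative, hence equal to
$\e^{\bar ut}$. Thus, with $\widetilde J_t:=\e^{-\bar ut}J_t$,
\begin{equation}\label{eq_quasi}
\int\d\mu\,(\psi\circ f_t)\widetilde J_t=\int\d\mu\,\psi.
\end{equation}

\begin{Lemma}\label{Lemma_isometry}
Let $\vartheta$ and $X\vartheta$ be continuous real functions with $|X\vartheta|\le1/2$.
Then,
$$
(W\psi)(x):=\big((1+X\vartheta(x))\widetilde J_{\vartheta(x)}(x)\big)^{1/2}\,
\psi\big(f_{\vartheta(x)}x\big)
$$
defines an isometry of $\mathrm L^2(M,\mu)$.
\end{Lemma}

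\begin{proof}
For each $x$, the map $a\mapsto a+\vartheta(f_ax)$ is a diffeomorphism of $\R$. Its
inverse has the form $a\mapsto a+\vartheta^*(f_ax)$ for a function $\vartheta^*$ on $M$.
Take $\eta\ge0$ with $\int\eta=1$. Using \eqref{eq_quasi}, this change of variable, and
\eqref{eq_quasi} again, we get
\begin{align*}
\|W\psi\|^2
&=\iint\d\mu\,\d a\,\eta(a)|W\psi|^2(f_ax)\widetilde J_a(x)\\
&=\iint\d\mu\,\d a\,\eta\big(a+\vartheta^*(f_ax)\big)|\psi|^2(f_ax)\widetilde J_a(x)
=\|\psi\|^2.\qedhere
\end{align*}
\end{proof}

For $S\in\R$ and $\kappa$ of bounded variation with compact support, we define
$$
A^\kappa_kv:=\int\d a\,\kappa(a)\,v\circ f_{\eps_ka},\qquad
B^S_kv:=\int_0^S\d r\,v\circ\phi_{r/\eps_k}.
$$

\begin{Lemma}\label{Lemma_square}
With constants depending on $\kappa$ only through bounds on its support and variation,
one has
\begin{enumerate}
\item[(a)] $\|A^\kappa_kB^S_ku-B^S_kA^\kappa_ku\|_\infty\lesssim\eps_k|S|$,
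\item[(b)] $\sum_k\|A^\kappa_ku\|^2\lesssim1$ if $\int\kappa=0$,
\item[(c)] $\sum_k\|(B^S_k-SB^1_k)u\|^2\lesssim(1+|S|)^4$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) By \eqref{eq_s_star}, $f_{\eps_ka}\phi_{r/\eps_k}x=\phi_{r'/\eps_k}f_{\eps_ka}x$ with
$\d r'/\d r=1+O(\eps_k)$. It suffices to change variable.

(b) By \eqref{eq_quasi}, $\|v\|^2\lesssim\int\d\mu\int_0^1\d a\,|v(f_ax)|^2$. For fixed
$x$, apply Plancherel's theorem to the restriction of $a\mapsto u(f_ax)$ to a fixed
interval, and use $|\widehat\kappa(\xi)|\lesssim\min(|\xi|,|\xi|^{-1})$.

(c) This follows from the spectral theorem for $\{\U_s\}$ and the bound
$$
|\xi|^{-1}\big|\e^{iS\xi}-1-S(\e^{i\xi}-1)\big|
\lesssim(1+|S|)^2\min(|\xi|,|\xi|^{-1}).\qedhere
$$
\end{proof}

\begin{Theorem}[$W^{\rm u}$ flows]\label{Thm_Wu}
Every minimal $W^{\rm u}$ flow satisfying Assumption \ref{ass_Marcus} has countable
Lebesgue spectrum.
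\end{Theorem}

\begin{proof}
We check the hypothesis of Proposition \ref{Prop_Lebesgue}, omitting the index $k$. Fix
$\eta\in C^\infty_{\rm c}(\R)$ with $\int\eta=1$, and set $m:=A^\eta B^1u$. By unique
ergodicity, $m\to\bar u$ uniformly as $k\to\infty$. Moreover,
$$
\eps Xm=-A^{\eta'}B^1u=-B^1A^{\eta'}u+O(\eps)
$$
tends to $0$ uniformly, since $u$ is uniformly continuous. So, for large $k$ and
$t\in[0,\eps]$, Lemma \ref{Lemma_isometry} applies to $\vartheta:=-t/m$, and the weight in
the resulting isometry $W$ is $1+O(\eps+|B^1A^{\eta'}u|)$.

Fix $x$, and set $b:=\vartheta(x)/\eps\in[-2/\bar u,0]$, $S:=\eps\,\e^ts$ and
$\kappa_b:=-1_{[b,0]}$. Then $\e^ts-s=-Sb\,m(x)+O(\eps|S|)$. By \eqref{eq_s_star} and
Lemma \ref{Lemma_square}(a), we have at the point $x$
\begin{align*}
s^*(\eps b,\e^ts,x)-s
&=B^SA^{\kappa_b}u-Sb\,A^\eta B^1u+O(\eps|S|)\\
&=B^SA^{\kappa_b-b\eta}u+b\,A^\eta(B^S-SB^1)u+O(\eps|S|).
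\end{align*}
Take $\|\varphi\|_\Lip\le1$. Since
$\varphi(\phi_{\e^ts}x)=\varphi\big(\phi_{s^*(\eps b,\e^ts,x)}f_{\eps b}x\big)+O(\eps)$, we
obtain at $x$
$$
|W\U_s\varphi-\U_{\e^ts}\varphi|\lesssim\eps(1+|S|)+|B^1A^{\eta'}u|
+|B^SA^{\kappa_b-b\eta}u|+|A^\eta(B^S-SB^1)u|.
$$
We square this, change variables from $(t,s)$ to $(b,S)$ at fixed $x$, which gives
$\d t\,\d s\lesssim\d b\,\d S$, and then integrate in $x$. As $\|B^S\|\le|S|$ and
$\|A^\eta\|\lesssim1$, the result is
$$
d_k(\varphi)^2\lesssim\eps_k^2+\|A^{\eta'}_ku\|^2
+\int_{-2/\bar u}^0\d b\,\|A_k^{\kappa_b-b\eta}u\|^2
+\int_\R\d S\,\frac{\|(B^S_k-SB^1_k)u\|^2}{(1+|S|)^6}.
$$
The kernels $\eta'$ and $\kappa_b-b\eta$ have integral zero, so the right-hand side is
summable by Lemma \ref{Lemma_square}.
\end{proof}

Theorem \ref{Thm_Wu} applies to the horocycle flow, parametrised by arc length, of any
smooth compact connected orientable surface of negative curvature. Indeed, this flow is
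minimal (see \cite{Mar77}), and \eqref{eq_s_star} holds with $u$ the geodesic curvature
of the horocycles, which is continuous. Dividing the speed by a positive function
$\alpha$ replaces $u$ by $u+X\alpha/\alpha$. So the theorem also applies to every time
change with $\alpha$ and $X\alpha$ continuous, and in particular to every $C^1$ time
change.

\section{Time changes in constant curvature}\label{Sec_constant}

In this section, we locate the critical regularity for time changes of the classical
horocycle flow. Let $\Gamma$ be a torsion-free lattice in $G:=\mathrm{PSL}(2,\R)$, and
let $\nu$ be the Haar probability measure on $M:=\Gamma\backslash G$. The matrices
$$
X:=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\quad
U:=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad
V:=\begin{pmatrix}0&0\\1&0\end{pmatrix}
$$
act as skew-adjoint operators in $\mathrm L^2(M,\nu)$, with $[X,U]=U$, $[X,V]=-V$ and
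$[U,V]=2X$. We set $h_sx:=x\exp(sU)$ and $f_tx:=x\exp(-tX)$, so that
$f_th_s=h_{\e^ts}f_t$. For a Borel function $\alpha$ with
$0<\inf\alpha\le\sup\alpha<\infty$, the time change $\{\phi_s\}$ is defined by
\begin{equation}\label{eq_time}
\phi_sx=h_Sx\quad\hbox{if}\quad s=\int_0^S\d r\,\alpha(h_rx).
\end{equation}
It is ergodic for the invariant probability measure $\mu$ proportional to $\alpha\nu$.
Norms below are taken in $\mathrm L^2(M,\nu)$.

\subsection{Lebesgue spectrum above the exponent $1/2$}

The following assumption holds if $\alpha$ is of H\"older or Sobolev class of order
$\beta>1/2$.

\begin{Assumption}\label{ass_Besov}
The modulus
$\omega(\delta):=\sup_{\mathrm{dist}(g,\mathrm{id})\le\delta}\|\alpha(\cdot\,g)-\alpha\|$
satisfies $\int_0^1\d\delta\,\delta^{-3/2}\omega(\delta)<\infty$.
\end{Assumption}

Write $U=iP$, set $Q_k:=(\eps_k^2+P^2)^{-1/2}$, and consider the seminorm
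$$
\mathcal N(v)^2:=\sum_{k\ge3}\,\sup_{0\le t\le\eps_k}
\Big(\|(\e^{tX}-1)v\|^2+\|Q_k(\e^{tX}-1)v\|^2\Big).
$$
We estimate it by commuting $V$ with a bounded monotone function of $P$, a device going
back to C. R. Putnam and T. Kato (see \cite{Kat68}).

\begin{Lemma}\label{Lemma_trace}
Every smooth vector $v$ satisfies
$\mathcal N(v)^2\lesssim\|v\|\big(\|v\|+\|Xv\|+\|Vv\|\big)$.
\end{Lemma}

\begin{proof}
Omit the index $k$ and set $w:=(1-\eps X)^{-1}v$. This is a $C^3$ vector since
$\eps\le1/8$, and $Vw=(1-\eps-\eps X)^{-1}Vv$ since $VX=(X+1)V$. The bound
$\sum_k\min(1,\eps_k^2x^2)\lesssim|x|$ and the spectral theorem for $X$ give
\begin{equation}\label{eq_easy}
\sum_k\Big(\|w-v\|^2+\sup_{0\le t\le\eps}\|(\e^{tX}-1)v\|^2\Big)\lesssim\|v\|\,\|Xv\|.
\end{equation}
Next, $(\e^{tX}-1)v=\int_0^t\d a\,\e^{aX}Xw-\eps(\e^{tX}-1)Xw$, and
$\e^{aX}P\e^{-aX}=\e^aP$. Hence $\|Q(\e^{tX}-1)v\|\lesssim\eps\|QXw\|$ for
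$0\le t\le\eps$.

To bound $\|QXw\|$, let
$$
\Xi:=\arctan(P/\eps)=\frac1{2i}\int_0^\infty\frac{\d s}s\,\e^{-\eps s}(\e^{sU}-\e^{-sU}).
$$
The commutation relations give $[V,\e^{sU}]=-s(\e^{sU}X+X\e^{sU})$, and therefore
$$
[V,\Xi]w=i\eps(Q^2X+XQ^2)w=2i\eps(Q^2X-P^2Q^4)w.
$$
Taking the scalar product with $Xw$, we obtain
$$
\eps^2\|QXw\|^2\le\eps\,|\langle Xw,[V,\Xi]w\rangle|+\|\eps P^2Q^3w\|^2.
$$
The operators $\Xi$ and $[X,\Xi]=\eps PQ^2$ are bounded uniformly in $\eps$. By
interpolation, $\Xi$ is uniformly bounded on the domain of $\Lambda:=(1-X^2)^{1/4}$.
Since $\langle Xw,V\Xi w\rangle=-\langle(X+1)Vw,\Xi w\rangle$, it follows that
$$
\eps^2\|QXw\|^2\lesssim\|\eps^{1/2}\Lambda w\|\,\|\eps^{1/2}\Lambda Vw\|
+\|\eps P^2Q^3v\|^2+\|w-v\|^2.
$$
The sums $\sum_k\eps_k\langle x\rangle/(1+\eps_k^2x^2)$ and
$\sum_k\eps_k^2x^4/(\eps_k^2+x^2)^3$ are bounded uniformly in $x$. So, the
Cauchy--Schwarz inequality and \eqref{eq_easy} bound the sum over $k$ by a constant
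times $\|v\|\|Vv\|+\|v\|^2+\|v\|\|Xv\|$.
\end{proof}

\begin{Theorem}[Above the exponent $1/2$]\label{Thm_above}
Under Assumption \ref{ass_Besov}, the flow $\{\phi_s\}$ has countable Lebesgue spectrum.
\end{Theorem}

\begin{proof}
Let $\alpha_n$ be a mollification of $\alpha$ at scale $2^{-n}$ by right translations.
Then $\|\alpha-\alpha_n\|\le\omega(2^{-n})$ and
$\|X\alpha_n\|+\|V\alpha_n\|\lesssim2^n\omega(2^{-n})$. Lemma \ref{Lemma_trace} gives
$\mathcal N(\alpha_{n+1}-\alpha_n)\lesssim2^{n/2}\omega(2^{-n})$, which is summable. Thus
$\mathcal N(\alpha)<\infty$, by Fatou's lemma.

For $0\le t\le\eps_k$, set $v:=\alpha\circ f_{-t}-\alpha=(\e^{tX}-1)\alpha$. The operator
$W\psi:=(1+v/\alpha)^{1/2}\,\psi\circ f_{-t}$ is unitary in $\mathrm L^2(M,\mu)$. Define
$S=S(x,s)$ by $\e^ts=\int_0^S\d r\,\alpha(h_rx)$. Then
$f_{-t}\phi_{\e^ts}x=h_{\e^{-t}S}f_{-t}x=\phi_{s'}f_{-t}x$, with
$$
s'=\e^{-t}\int_0^S\d r\,\alpha(f_{-t}h_rx)=s+\e^{-t}\int_0^S\d r\,v(h_rx).
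$$
So, if $\|\varphi\|_\Lip\le1$,
$$
|W\U_s\varphi-\U_{\e^ts}\varphi|(x)\lesssim\eps_k+|v(x)|+\Big|\int_0^S\d r\,v(h_rx)\Big|.
$$
For fixed $x$, the map $s\mapsto S$ is uniformly bi-Lipschitz. We change to the variable
$S$, integrate in $x$, and apply the spectral theorem for $P$ with
$$
\eps_k\int_\R\d S\,\frac{|\e^{iSp}-1|^2}{p^2(1+\eps_k|S|)^6}\lesssim\frac1{\eps_k^2+p^2}.
$$
This gives $d_k(\varphi)^2\lesssim\eps_k^2+\sup_{0\le t\le\eps_k}(\|v\|^2+\|Q_kv\|^2)$.
Since $\mathcal N(\alpha)<\infty$, Proposition \ref{Prop_Lebesgue} applies.
\end{proof}

\subsection{An eigenvalue at the exponent $1/2$}

From now on, $M$ is compact. The number of times that an orbit crosses a transversal $D$
is an integer-valued cocycle. We show that, for a suitable random $D$, it is
cohomologous to the integral of a $C^{1/2}$ function. We start with coordinates and two
counting lemmas.

On an open dense subset of $G$, we use the coordinates $y>0$ and $r,b\in\R$ given by
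$$
g=\begin{pmatrix}1/y&b\\r/y&y+br\end{pmatrix}.
$$
The Haar measure is proportional to $y^{-2}\d y\,\d r\,\d b$, and
\begin{equation}\label{eq_fields}
U=y^{-1}\partial_b,\qquad X=-\tfrac12(y\partial_y+b\partial_b),\qquad
V=y^2(\partial_r-b\partial_y).
\end{equation}
We write $\nabla:=(X,U,V)$ and $\Per A(\Gamma g):=\sum_{\gamma\in\Gamma}A(\gamma g)$. For
$\theta(y,r)$ bounded with compact support, the weighted number of crossings of
$\{b=0\}$ is
$$
N_\theta(\cdot\,,s):=\Per\big(\theta\,(1_{b+s/y>0}-1_{b>0})\big).
$$
Suppose that $A$ is smooth with compact support and that $\int\d b\,A=\theta$. Then
$\Psi:=\int_{-\infty}^b\d b'\,A-\theta\,1_{b>0}$ has compact support, and
\begin{equation}\label{eq_cohom}
\int_0^s\d s'\,\Per(A/y)(h_{s'}x)=\Per\Psi(h_sx)-\Per\Psi(x)+N_\theta(x,s).
\end{equation}

\begin{Lemma}\label{Lemma_lattice}
For $g\in G$ and $B\ge1$, let $\Omega$ be the set of points of $\Gamma g$ with
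$1\le y\le4$ and $|b|\le B$. The following holds uniformly in $g$ and $B$.
\begin{enumerate}
\item[(a)] For any interval $J$, the number of points of $\Omega$ with $r\in J$ is
$\lesssim1+B|J|$.
\item[(b)] There is $c>0$ such that, for any rectangle
$\mathcal R\subset[1,4]\times\R$ with sides in $[B^{-c},1]$, the number of points of
$\Omega$ with $(y,r)\in\mathcal R$ is $\lesssim B|\mathcal R|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) We may assume $|J|=1/B$. The map $(y,r,b)\mapsto(y,B(r-r_0),b/B)$ is the composition
of a left and a right translation. So the points to be counted lie in $g_1\mathcal Kg_2$,
with $\mathcal K$ a fixed compact set. Their number is at most
$\#(\Gamma\cap g_1\mathcal K\mathcal K^{-1}g_1^{-1})$, which is bounded because $\Gamma$
is cocompact.

(b) By \cite{Bur90} (see also \cite{FF03}), there are $c_0>0$ and $q\in\mathbb N$ such
that
$$
\Big|\frac1T\int_0^T\d s\,\psi(h_sx)-\int\d\nu\,\psi\Big|\lesssim T^{-c_0}\|\psi\|_{C^q}
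$$
for all $x\in M$ and $T\ge1$. Take $\psi=\Per A$, with $A\ge0$ a bump function equal to
$1$ on $\mathcal R\times[-1,1]$ such that $\int A\lesssim|\mathcal R|$ and
$\|\psi\|_{C^q}\lesssim B^{cq}$. Each point to be counted contributes at least $1$ to
$\int_{-4B}^{4B}\d s\,\psi(h_s\Gamma g)$. This integral is
$\lesssim B|\mathcal R|+B^{1-c_0+cq}$, and we take $c=c_0/(q+2)$.
\end{proof}

We now define the random boundary of $D$. Set $\tau_k:=2^{-10k}$ and $w_k:=2^{-17k}$. Fix
$\chi\in C^\infty_{\rm c}((-1,1);[0,1])$ equal to $1$ on $[-\frac12,\frac12]$, and a
smooth function $\xi_0:\R\to[2,3]$ with bounded derivatives. Let $\varpi_{m,j}$ be
independent and uniform on $[0,2\pi]$, let $\F_k:=\sigma(\varpi_{m,j}:m\le k)$, and set
$$
\xi_k(r):=\xi_0(r)+\sum_{m=1}^k\tau_m\cos\Big(\sum_{j\in\Z}\varpi_{m,j}\,\chi(r/w_m-j)\Big),
\qquad\xi:=\lim_k\xi_k.
$$
We have $|\xi_k^{(n)}|\le C_n\tau_kw_k^{-n}$ for $n\ge1$. For each $r$, the arguments of
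the cosines are uniform modulo $2\pi$. Hence $(\xi-\xi_k)(r)/\tau_k\in[-1,1]$ is
independent of $\F_k$, and its distribution function $\Phi$ depends neither on $k$ nor
on $r$. The function $\Phi$ is smooth, because the characteristic function is the
product of Bessel functions $\prod_{m\ge1}\mathrm J_0(\tau_m\,\cdot\,)$, which decays
faster than any power. Thus
$$
n_k(y,r):=\Prob\big(\xi(r)<y\mid\F_k\big)=\Phi\big((y-\xi_k(r))/\tau_k\big)
$$
is a martingale of smooth functions.

Take $\chi_0\in C^\infty_{\rm c}((-1,1))$ with $\sum_j\chi_0(\cdot-j)=1$. At a given level
$k$, and for $0\le j\le1/w_k$, set $r_j:=jw_k$, $y_j:=\xi_k(r_j)$ and
$$
\theta_{k,j}:=\chi_0(r/w_k-j)(n_{k+1}-n_k)=:\Theta_{k,j}(Y,\varrho),\qquad
Y:=\frac{y-y_j}{\tau_k},\quad\varrho:=\frac{r-r_j}{w_k}.
$$
The functions $\Theta_{k,j}$ lie in a deterministic bounded subset of
$C^\infty_{\rm c}(\R^2)$. Given $\F_k$, they have mean zero, and those with $j$ in a
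fixed class modulo $3$ are independent.

Set $L:=\tau_k/w_k=2^{7k}$ and $R:=2^{2k}$. To a triple $T=(B,\rho,\upsilon)$ we
associate the number $\mathfrak m_T:=B\rho\upsilon/w_k$ and the $\F_k$-measurable tubes
$$
T_j:=\big\{|b|\le B,\ |r-r_j|\le\rho,\ |y+b(r-r_j)-y_j|\le\upsilon\big\}.
$$
We only use the triples
\begin{align}
&(2^iL,\,2^{-l},\,2^i\tau_k),&&0\le i\le2k,\quad10k<l\le11k,\label{eq_T1}\\
&(RL,\,2^iw_k,\,3\cdot2^iR\tau_k),&&0\le i\le7k.\label{eq_T2}
\end{align}
All of them satisfy $2^{7k}\le B\le RL$, $w_k\le\rho\le\tau_k\le\upsilon\le3\cdot2^{-k}$,
and
\begin{equation}\label{eq_triple}
B\rho\le2^{-k},\qquad B\max(\upsilon,\rho^{10/17})\ge2^{k/2}.
\end{equation}
For large $k$, all the tubes with a given index $j$ lie in the box
$$
\mathcal B_j:=\{|b|\le RL,\ |r-r_j|\le\tau_k,\ 1\le y\le4\},
$$
and $\#(\Gamma g\cap\mathcal B_j)\lesssim1$ by Lemma \ref{Lemma_lattice}(a). The proof
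of the next lemma is a concentration argument of the type used by P. Shmerkin and V.
Suomala \cite{SS18}.

\begin{Lemma}\label{Lemma_count}
There is $C>0$ such that, for all large $k$, all $g\in G$ and all triples
\eqref{eq_T1}--\eqref{eq_T2},
$$
\Prob\Big(\sum_j\#(\Gamma g\cap T_j)>C\mathfrak m_T\Big)\le\e^{-k^2}.
$$
\end{Lemma}

\begin{proof}
Consider the pairs $(p,j)$ with $p=(y_p,r_p,b_p)\in\Omega$ and $|r_p-r_j|\le\rho$. Let
$Z$ be the number of pairs with $|y_p+b_p(r_p-r_j)-\xi(r_j)|\le2\upsilon$, and let
$Z_m:=\E(Z\mid\F_m)$. The sum to be estimated is at most $Z_k$. The contribution of a
pair to $Z_m$ depends only on $\xi_m(r_j)$, and is
$\lesssim\upsilon/\max(\upsilon,\tau_m)$.

Let $m_0:=\lceil\log_2k\rceil$. For large $k$, a pair contributes to $Z_{m_0}$ only if
$|y_p-\xi_{m_0}(r_p)|\lesssim\tau_{m_0}$ and $r_p\in[-1,2]$. This region is covered by
$O(1/w_{m_0})$ rectangles with sides $\tau_{m_0}$ and $w_{m_0}$. By Lemma
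\ref{Lemma_lattice}(b), it contains $O(B\tau_{m_0})$ points $p$, and each of them belongs
to $O(\rho/w_k)$ pairs. Hence $Z_{m_0}\le C_0\mathfrak m_T$ with a deterministic constant
$C_0$.

Now let $m_0\le m<k$, and divide $\R$ into intervals of length $w_m$. By Lemma
\ref{Lemma_lattice}(a), the number of pairs with $r_j$ in one interval is
$\lesssim(1+Bw_m)\min(w_m,\rho)/w_k$. As $\tau_m=w_m^{10/17}$, we have
$\min(w_m,\rho)/\tau_m\le\rho^{7/17}$. So, by \eqref{eq_triple}, the contribution of one
interval to $Z_{m+1}$ is at most a constant times
$$
\mathfrak m_T\left(\frac{\min(w_m,\rho)}{B\rho\max(\upsilon,\tau_m)}+\frac{w_m}{\tau_m}\right)
\le\mathfrak m_T\big(2^{-k/2}+2^{-7m}\big)\lesssim k^{-7}\mathfrak m_T.
$$
Given $\F_m$, the contributions of intervals of the same parity are independent, and the
sum of their variances is $\lesssim k^{-7}\mathfrak m_TZ_m$. On the event
$Z_m\le(C_0+1)\mathfrak m_T$, Bernstein's inequality therefore gives
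$$
\Prob\big(Z_{m+1}>Z_m+\mathfrak m_T/k\mid\F_m\big)\le2\e^{-ck^5}.
$$
Summing over $m$, we get $\Prob(Z_k>(C_0+1)\mathfrak m_T)\le2k\,\e^{-ck^5}$.
\end{proof}

Next, we spread each $\theta_{k,j}$ along the flow by inverting a Radon transform. There
are $k$ dyadic frequencies at which this can be done at the same cost. Using all of them
gains the factor $1/k$ in (b) below, which is what allows us to reach the exponent
$1/2$.

\begin{Lemma}\label{Lemma_Radon}
Let $k$ be large and $I_k:=\{10k+1,\dots,11k\}\cup\{17k\}$. There are smooth real
functions $A_{k,j,l}$, $l\in I_k$, which given $\F_k$ depend linearly on $\theta_{k,j}$,
with the following properties.
\begin{enumerate}
\item[(a)] $\sum_l\int\d b\,A_{k,j,l}=\theta_{k,j}$.
\item[(b)] For each $l$, there are deterministic $c_T\ge0$, indexed by the triples
\eqref{eq_T1}--\eqref{eq_T2}, such that
$$
|A_{k,j,l}/y|+2^{-l}|\nabla(A_{k,j,l}/y)|\le\sum_Tc_T1_{T_j},\qquad
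\sum_Tc_T\mathfrak m_T^{1/2}\lesssim\frac{2^{-l/2}}k.
$$
The second derivatives are $O(2^{Ck})$.
\item[(c)] The function $\Psi_{k,j}$ associated in \eqref{eq_cohom} with
$\sum_lA_{k,j,l}$ is supported in $\mathcal B_j$, and
$\|\Psi_{k,j}\|^2_{\mathrm L^2(G)}\lesssim k2^{-k}w_k$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Set $\Theta:=\Theta_{k,j}$, $\zeta:=b/L$ and
$z:=Y+\zeta\varrho=(y+b(r-r_j)-y_j)/\tau_k$. Define
$$
F(\zeta,z):=\frac1{(2\pi)^2}\int_\R\d\lambda\,\widehat\Theta(\lambda,\zeta\lambda)\,
|\lambda|\,\e^{i\lambda z}.
$$
Fourier inversion gives $\int\d\zeta\,F(\zeta,Y+\zeta\varrho)=\Theta(Y,\varrho)$. After
rescaling $\lambda$, a derivative of order $n$ of $F$ is $\langle\zeta\rangle^{-2-n}$
times the Fourier transform at $z/\langle\zeta\rangle$ of $\lambda^n|\lambda|$ times a
function in a bounded subset of the Schwartz space. Hence
$|\partial^nF|\lesssim(1+|\zeta|+|z|)^{-2-n}$. The same bounds hold for
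$F_R:=\chi(\zeta/R)\chi(z/R)F$. Let
$$
e(Y,\varrho):=\int\d\zeta\,(F-F_R)(\zeta,Y+\zeta\varrho).
$$
The line of integration has length element $\langle\varrho\rangle\d\zeta$ and lies at
distance $|Y|/\langle\varrho\rangle$ from the origin. Therefore,
\begin{equation}\label{eq_line}
\int\d\zeta\,|F(\zeta,Y+\zeta\varrho)|\lesssim\frac1{\langle\varrho\rangle+|Y|},\qquad
|e|+|\partial_\varrho e|+R|\partial_Ye|\lesssim\frac1{R\langle\varrho\rangle}.
\end{equation}
Moreover $e=0$ for $|Y|>R(1+|\varrho|)$, since $\Theta$ and $F_R$ both vanish there. Fix
$\eta\in C^\infty_{\rm c}((-1,1))$ with $\int\eta=1$. Set
$\chi_l:=\chi(2^l(r-r_j))$, $\bar\chi:=k^{-1}\sum_{10k<l\le11k}\chi_l$, and
$$
A_{k,j,l}:=\frac{\chi_l\,F_R(\zeta,z)}{kL}\quad(10k<l\le11k),\qquad
A_{k,j,17k}:=\frac{\bar\chi\,e(Y,\varrho)\,\eta(\zeta/R)}{RL}.
$$

(a) The sum of the integrals is $\bar\chi(\Theta-e)+\bar\chi e$, and $\bar\chi=1$ on the
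support of $\theta_{k,j}$.

(b) Let $l\le11k$. By \eqref{eq_fields}, $V\zeta=Vz=0$. On the support, we have
$|\nabla z|\lesssim2^{10k}$, $|\nabla\zeta|\lesssim R$, $|\nabla y|\lesssim RL$ and
$|\nabla\chi_l|\lesssim2^l$. So the first bound holds with the triples \eqref{eq_T1} for
this $l$ and $c_T=C4^{-i}/(kL)$. As $\mathfrak m_T=4^iL^22^{-l}$, we get
$c_T\mathfrak m_T^{1/2}=C2^{-i}2^{-l/2}/k$, and we sum over $i$.

For $l=17k$, we have $|\nabla\varrho|\lesssim2^l$ and $|\nabla Y|\lesssim R2^l$. On the
part of the support where $|\varrho|\le2^i$, we have $|z|\le3\cdot2^iR$. By
\eqref{eq_line}, the first bound holds with the triples \eqref{eq_T2} and
$c_T=C2^{-i}/(R^2L)$. As $\mathfrak m_T=3\cdot4^iR^2L\tau_k$, we get
$\sum_Tc_T\mathfrak m_T^{1/2}\lesssim k\,2^{-l/2}/R\lesssim2^{-l/2}/k$. The bound on
second derivatives is clear from the formulas.

(c) The claim on the support follows from (a). By \eqref{eq_line},
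$|\Psi_{k,j}|\lesssim(\langle\varrho\rangle+|Y|)^{-1}$, and $|\varrho|\le2^{7k}$ on
$\mathcal B_j$. So
$\|\Psi_{k,j}\|^2_{\mathrm L^2(G)}\lesssim k\,RL\,\tau_kw_k=k2^{-k}w_k$.
\end{proof}

\begin{Theorem}[Eigenvalue at the exponent $1/2$]\label{Thm_half}
If $M$ is compact, there is a positive function $\alpha\in C^{1/2}(M)$ such that the
flow \eqref{eq_time} has a non-constant measurable eigenfunction.
\end{Theorem}

\begin{proof}
Fix a large $k_0$ and define
$$
a_l:=\sum_{k\ge k_0,\ l\in I_k}\ \sum_j\Per(A_{k,j,l}/y),\qquad
\psi_k:=\sum_j\Per\Psi_{k,j}.
$$
In $a_l$, only levels $l/17\le k<l/10$ occur.

We first show that $\sum_la_l\in C^{1/2}(M)$ almost surely. Fix $x=\Gamma g$, and let
$\Delta$ be $a_l(x)$ or a component of $2^{-l}\nabla a_l(x)$. Splitting $j$ modulo $3$
writes $\Delta$ as a sum of three martingales. Their increments, indexed by $(k,j)$, are
bounded by the $\F_k$-measurable numbers $m_{k,j}:=\sum_Tc_T\#(\Gamma g\cap T_j)$. Since
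$\#(\Gamma g\cap T_j)\lesssim1$, Minkowski's inequality and Lemmas \ref{Lemma_count} and
\ref{Lemma_Radon}(b) give
$$
\sum_{k,j}m_{k,j}^2\lesssim\sum_k\Big(\sum_Tc_T\mathfrak m_T^{1/2}\Big)^2
\lesssim\sum_{l/17\le k<l/10}\frac{2^{-l}}{k^2}\lesssim\frac{2^{-l}}l
$$
outside an event of probability $O(\e^{-cl^2})$. The Azuma--Hoeffding inequality, in its
form with predictable bounds, now gives for any $\Lambda>0$
$$
\Prob\big(|\Delta|>\Lambda2^{-l/2}\big)\lesssim\e^{-c\Lambda^2l}+\e^{-cl^2}.
$$
The second derivatives of $a_l$ are $O(2^{Cl})$, so it suffices to control $\Delta$ on a
deterministic net of $2^{C'l}$ points. Taking $\Lambda$ large and using the
Borel--Cantelli lemma, we obtain almost surely
$$
\|a_l\|_\infty+2^{-l}\|\nabla a_l\|_\infty=O(2^{-l/2}).
$$
As $\sum_l\min(2^{-l/2},2^{l/2}\delta)\lesssim\delta^{1/2}$, the series $\sum_la_l$
defines a $C^{1/2}$ function.

Next, terms with $j$ in the same class modulo $3$ are orthogonal in expectation, and
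$\|\Per A\|\lesssim\|A\|_{\mathrm L^2(G)}$ for $A$ supported in $\mathcal B_j$. The tube
$T_j$ has Haar measure $O(w_k\mathfrak m_T)$. So, Lemma \ref{Lemma_Radon} gives
$$
\E\|\psi_k\|^2\lesssim k2^{-k},\qquad
\E\Big\|\sum_j\Per(A_{k,j,l}/y)\Big\|^2\lesssim2^{-l}.
$$
Almost surely, the series $\sum_k\psi_k$ and the double series in $(k,l)$ defining
$\sum_la_l$ thus converge absolutely in $\mathrm L^2(M,\nu)$.

Take a non-zero $\vartheta\in C^\infty_{\rm c}((0,1);[0,1])$. Perform the construction
for $\xi_0=2$ and for $\xi_0=2+\vartheta$, with the same variables $\varpi_{m,j}$, and
mark the objects of the second one with a prime. Fix an outcome for which the above holds
for both. The function $n_k-n'_k$ is smooth, has compact support and vanishes for
$r\notin[0,1]$. Its increment from level $k$ to level $k+1$ is
$\sum_j(\theta_{k,j}-\theta'_{k,j})$, and it converges in $\mathrm L^1$ to the indicator
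function of
$$
D:=\{(y,r):\xi(r)<y<\xi(r)+\vartheta(r)\}.
$$
We apply \eqref{eq_cohom} to $(n_{k_0}-n'_{k_0})\eta(b)$ and to each
$\sum_l(A_{k,j,l}-A'_{k,j,l})$, and we sum. Since
$\|N_\theta(\cdot\,,s)\|_1\lesssim|s|\,\|\theta\|_1$, we obtain real functions
$a\in C^{1/2}(M)$ and $\psi\in\mathrm L^2(M,\nu)$ such that, for each $S$ and almost every
$x$,
\begin{equation}\label{eq_final}
\int_0^S\d s\,a(h_sx)=\psi(h_Sx)-\psi(x)+N_{1_D}(x,S).
\end{equation}
The last term is an integer, and its mean is positive for $S>0$. Hence
$\int\d\nu\,a>0$.

By unique ergodicity, $\alpha:=S_0^{-1}\int_0^{S_0}\d s\,a\circ h_s$ is positive for $S_0$
large, and it belongs to $C^{1/2}(M)$. We have $\alpha-a=U\psi_*$ with
$\psi_*:=\int_0^{S_0}\d s\,(1-s/S_0)\,a\circ h_s$. So, \eqref{eq_time} and
\eqref{eq_final} show that $\varphi:=\e^{2\pi i(\psi+\psi_*)}$ satisfies
$\varphi(\phi_sx)=\e^{2\pi is}\varphi(x)$ for almost every $(x,s)$. By strong continuity,
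$\U_s\varphi=\e^{2\pi is}\varphi$ for all $s$.
\end{proof}

We end with some comments on the scope of these results.

\begin{Remark}
(a) Theorems \ref{Thm_above} and \ref{Thm_half} settle the H\"older scale on compact
hyperbolic surfaces: all time changes of class $C^\beta$ have countable Lebesgue spectrum
if and only if $\beta>1/2$. The same exponent is the threshold for weak mixing and for
mixing.

(b) Theorem \ref{Thm_above} needs neither compactness nor smallness of the time change,
in contrast with the results of \cite{Tie12,Sim18} for surfaces of finite area. On the
other hand, our criterion does not give the bounded spectral densities obtained in
\cite{Rav25} for smooth time changes.

(c) For Sobolev time changes bounded above and below, the conclusion holds for every
order $\beta>1/2$ and, on compact surfaces, fails for every order $\beta<1/2$. We do not
decide the Sobolev order $1/2$ itself. Nor do we determine the critical H\"older exponent
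in variable curvature, where Theorem \ref{Thm_Wu} requires one continuous derivative
along the geodesic flow.
\end{Remark}

\end{document}
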